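\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\minus}{\smallsetminus}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Failure of the global Torelli theorem for $G_2$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the period map, which sends a torsion-free $G_2$-structure on a
compact 7-manifold to the cohomology class of its 3-form. By deforming
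asymptotically cylindrical Calabi--Yau threefolds around nodal degenerations,
we show that for twisted connected sums of Fano type this map has infinite
fibres, even on one connected component of the deformation space. A generic
class in the image is represented by infinitely many deformation equivalent
holonomy $G_2$ metrics with different volumes. We also find the image of the
period map, up to a discrete set of rational rays, for every simply-connected
$G_2$-manifold with $b^2=0$ and $b^3\ge3$. On Joyce's first example, the volumes
of the torsion-free $G_2$-structures in a single class can be dense in
$(0,\infty)$.
\end{abstract}

\maketitle

On a compact complex manifold with $c_1=0$, each K\"ahler class contains exactly
one Ricci-flat K\"ahler metric. On a compact 7-manifold $M$ with holonomy $G_2$
the place of the K\"ahler form is taken by a 3-form $\ph$, and the known
counterpart of this statement is local. Joyce proved that
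$\ph\mapsto[\ph]\in H^3(M,\R)$ is a local diffeomorphism on the deformation space
of torsion-free $G_2$-structures. He pointed out that this leaves open whether
the map is injective and what its image is \cite[\S10.4]{joyce}. A related
question comes from Hitchin's variational principle \cite{hitchin}. A
torsion-free $G_2$-structure is a local maximum of the volume among the closed
$G_2$-structures in its class, and one would like to know whether it is a global
maximum.

In this paper we answer the questions on injectivity and on the maximum in the
negative, and we determine the image for a large class of examples. The main
tool is the deformation theory of asymptotically cylindrical Calabi--Yau
manifolds, begun by Kovalev \cite{kov-def} and developed in \cite{HHN,CMR}. We
apply it along loops around singular threefolds, keeping the geometry at
infinity fixed. The twisted connected sum \cite{kov,CHNP} turns these into loops
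of compact $G_2$-manifolds, whose monodromy has non-discrete orbits in $H^3$.

Crowley, Goette and Nordstr\"om \cite{CGN} showed that the moduli space of
holonomy $G_2$ metrics can be disconnected. Mayther \cite{mayther} showed that
Hitchin's functional is unbounded on certain classes of closed $G_2$-structures,
on manifolds which have no holonomy $G_2$ metrics. The idea of combining dense
orbits of the mapping class group with an openness property comes from work of
Verbitsky and Entov on hyper-K\"ahler manifolds \cite{verbitsky,EV}. Moore
\cite{moore} observed, in the study of attractor points, that the class of the
real part of a holomorphic volume form need not determine a Calabi--Yau
threefold.

The main results, Theorems~\ref{main} and~\ref{image}, are stated in
\S\ref{one}. In \S\ref{two} we explain how dense orbits produce
$G_2$-structures with equal periods. Theorem~\ref{main} is proved in
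\S\S\ref{three}--\ref{four} and Theorem~\ref{image} in \S\ref{five}. Two
examples are worked out in \S\ref{examples}.

\section{The periods of $G_2$-structures}
\label{one}

Throughout, $M$ is a compact, oriented, simply-connected 7-manifold. Homology
and cohomology have real coefficients unless stated otherwise, and $H^7(M)$ is
identified with~$\R$. A $G_2$-structure is given by a positive 3-form $\ph$,
which determines a metric and an orientation. We require the latter to be the
given orientation. The structure is {\em torsion-free} if $d\ph=0$ and
$d{*}\ph=0$. The metric is then Ricci-flat and, as $M$ is simply-connected, has
holonomy exactly~$G_2$.

Let $\T$ be the space of torsion-free $G_2$-structures on $M$ modulo the
diffeomorphisms isotopic to the identity. Two structures are {\em deformation
equivalent} if they lie in the same connected component of~$\T$. The {\em period
map} is
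$$
\pi:\T\to H^3(M),\qquad \pi(\ph)=[\ph].
$$
By \cite[Ch.~10]{joyce}, $\T$ is a smooth manifold, $\pi$ is a local
diffeomorphism, and every class $c$ in its image satisfies
\begin{equation}\label{necessary}
p_1(M)\cup c<0,\qquad x\cup x\cup c<0\quad\text{for all }0\ne x\in H^2(M).
\end{equation}

The orientation-preserving diffeomorphisms act on $\T$ and on $H^3(M)$, and
$\pi$ is equivariant. A global Torelli theorem would assert that two
torsion-free $G_2$-structures with equal periods are isometric, at least when
they are deformation equivalent. To measure how far this is from being true, we
say that a subset $B'\subset B$ of $\T$ is {\em dense in $B$ up to
diffeomorphism} if every open set meeting $B$ contains $f^*\ph$ for some
$\ph\in B'$ and some diffeomorphism~$f$.

\begin{thm}\label{main}
Let $M$ be a twisted connected sum with a sufficiently long neck, constructed as
in \S\ref{three} from Fano threefolds $Y_\pm$ with very ample anticanonical
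bundles. Let $\T_0$ be the connected component of $\T$ containing the glued
$G_2$-structure.

(i) There are linearly independent classes $L,L'\in H_3(M,\Z)$ with the
following property. If $\ph\in\T_0$ and the periods of $\ph$ over $L$ and $L'$
are linearly independent over~$\Q$, then $\T_0$ contains infinitely many
pairwise non-isometric structures in the class~$[\ph]$. The closure of the set
of their volumes contains an interval.

(ii) There is a linear subspace $E\subset H^3(M)$ of codimension at most
$$
1+b^2(Y_+)+b^3(Y_+)+b^2(Y_-)+b^3(Y_-)
$$
such that the following holds for all $c$ in a residual subset of $H^3(M)$. If
$c+E$ meets $\pi(\T_0)$, then $c\in\pi(\T_0)$ and $\T_0\cap\pi^{-1}(c)$ is dense
in $\T_0\cap\pi^{-1}(c+E)$ up to diffeomorphism.
\end{thm}

The hypothesis in (i) excludes only a countable union of hypersurfaces
in~$\T_0$. In particular, a holonomy $G_2$ structure need not maximize the
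volume in its class, even among its own deformations. When both Fano threefolds
are $\CP^3$, the space $\T_0$ has dimension 155 and $E$ has dimension at least
152 (see \S\ref{proj}).

Our second theorem applies to arbitrary $M$ and concerns all the components of
$\T$ together. Let $K\subset H^3(M)$ be the subspace on which the expressions
in~\eqref{necessary} vanish,
$$
K=\{v\in H^3(M): p_1(M)\cup v=0,\ \ x\cup y\cup v=0\text{ for all }x,y\in H^2(M)\}.
$$
We call a class {\em irrational} if it is not a real multiple of a class in
$H^3(M,\Q)$.

\begin{thm}\label{image}
Suppose that $\dim K\ge2$ and let $A$ be a translate of $K$ which meets the
image of~$\pi$. Then $A\minus\pi(\T)$ is a discrete set containing no irrational
classes. For each irrational $c\in A$, the fibre $\pi^{-1}(c)$ is dense in
$\pi^{-1}(A)$ up to diffeomorphism and contains infinitely many pairwise
non-isometric structures.
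\end{thm}

When $b^2(M)=0$ this says that the necessary condition~\eqref{necessary} is very
nearly sufficient.

\begin{cor}\label{half}
Suppose that $M$ admits a holonomy $G_2$ metric, $b^2(M)=0$ and $b^3(M)\ge3$.
Then the image of $\pi$ is the open half-space $\{c:p_1(M)\cup c<0\}$ with a
discrete, possibly empty, set of rational rays removed. These rays form finitely
many orbits under the diffeomorphisms of~$M$.
\end{cor}

\begin{rem}
The proof of Theorem~\ref{image} is soft, given the results of rational homotopy
theory on which it rests. The diffeomorphisms used there may permute the
components of~$\T$, so it does not imply Theorem~\ref{main}. Two questions are
not settled here. One is whether any rational rays really have to be removed in
Corollary~\ref{half}. The other is whether two torsion-free structures must be
isometric if they are joined by a path of closed $G_2$-structures in a {\em
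fixed} cohomology class. Along the paths that we construct the class varies.
\end{rem}

\section{Dense orbits and the volume}
\label{two}

\begin{lem}\label{volume}
Let $A\subset H^3(M)$ be an affine subspace of dimension at least~2 and let
$\ph\in\pi^{-1}(A)$. Then the volume is not constant on any neighbourhood of
$\ph$ in $\pi^{-1}(A)$.
\end{lem}

\begin{proof}
Use $\pi$ as a chart near~$\ph$. Let $\chi=\chi_1+\chi_7+\chi_{27}$ be a
harmonic 3-form, decomposed into types. Each component is harmonic, and the
second derivative of the volume in the direction $[\chi]$ is
$$
\tfrac13\bigl(\tfrac43\|\chi_1\|^2_{L^2}+\|\chi_7\|^2_{L^2}
-\|\chi_{27}\|^2_{L^2}\bigr),
$$
see \cite{hitchin} and \cite[\S10.3]{joyce}. The form $\chi_1$ is a constant
multiple of~$\ph$, and $\chi_7=0$ because $b^1(M)=0$. As $\dim A\ge2$, there is
a non-zero $[\chi]$ parallel to $A$ with $\chi_1=0$. In this direction the
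second derivative is negative.
\end{proof}

\begin{prop}\label{transfer}
Let $\Gamma$ be a group of orientation-preserving diffeomorphisms of $M$
preserving an open set $U\subset\T$. Suppose that the $\Gamma$-orbit of a class
$c$ is a dense subset of an affine subspace $A\subset H^3(M)$, where
$\dim A\ge2$ and $A$ meets $\pi(U)$. Then $U\cap\pi^{-1}(c)$ is non-empty and
dense in $U\cap\pi^{-1}(A)$ up to diffeomorphism. The closure of the set of
volumes of its elements contains the volume of each element of
$U\cap\pi^{-1}(A)$, and contains an interval.
\end{prop}

\begin{proof}
Let $U'\subset U$ be an open set meeting $\pi^{-1}(A)$. Then $\pi(U')$ is open
and meets~$A$, so there are $\psi\in U'$ and $f\in\Gamma$ with $[\psi]=f^*c$.
The structure $(f^{-1})^*\psi$ lies in $U\cap\pi^{-1}(c)$ and is isometric
to~$\psi$. The assertions on volumes follow from this, the continuity of the
volume and Lemma~\ref{volume}.
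\end{proof}

The dense orbits in Theorem~\ref{main} will come from the following classical
observation.

\begin{lem}\label{sl2}
Let $e,e'$ be vectors in a real vector space and let $\ell,\ell'$ be linear forms
with $\ell(e)=\ell'(e')=0$ and $|\ell(e')|=|\ell'(e)|=1$. Suppose that $\ell(c)$
and $\ell'(c)$ are linearly independent over~$\Q$. Then the orbit of $c$ under
the group generated by
$$
x\mapsto x+\ell(x)e\qquad\text{and}\qquad x\mapsto x+\ell'(x)e'
$$
is a dense subset of the plane $c+\R e+\R e'$.
\end{lem}

\begin{proof}
The plane is invariant and $(\ell,\ell')$ identifies it with~$\R^2$, where the
two maps act as elementary matrices generating $SL(2,\Z)$. By the Euclidean
algorithm, the orbit contains arbitrarily small vectors $(u,v)$ with $v\neq0$.
It also contains $(u+mv,v)$ for all $m\in\Z$, so its closure contains the first
coordinate axis. Hence the closure contains all the rational lines through the
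origin, and these are dense.
\end{proof}

\section{Families of asymptotically cylindrical Calabi--Yau threefolds}
\label{three}

Let $Y$ be a Fano threefold with $-K_Y$ very ample and put $\A=H^0(Y,-K_Y)$. Fix
a section $\sigma\in\A$ whose zero divisor $S$ is a smooth K3 surface, and a
K\"ahler form $\kappa$ on~$Y$. Let $(\om_I,\om_J,\om_K)$ be a hyper-K\"ahler
triple on $S$ such that $\om_I$ is the Ricci-flat K\"ahler form in the class of
$\kappa|_S$ and $\om_J+i\om_K$ is holomorphic. For $a\in\A$ define
\begin{align*}
Z_a&=\{(y,z)\in Y\times\CP^1:\sigma(y)=z\,a(y)\},\\
V_a&=Z_a\minus\{z=0\}=\{(y,w)\in Y\times\C: a(y)=w\,\sigma(y)\}.
\end{align*}
Let $C_a\subset S$ be the zero scheme of $a|_S$, and let $\Delta\subset\A$ be
the set of $a$ for which $C_a$ is not a smooth curve. For $a\notin\Delta$, the
threefold $Z_a$ is the blow-up of $Y$ along $C_a$, and the fibre $\{z=0\}$ is an
anticanonical divisor isomorphic to~$S$. We shall vary $a$ and keep the
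remaining data fixed.

Choose a smooth retraction $q$ of a neighbourhood of $S$ in $Y$ onto~$S$. Since
$d\sigma\ne0$ along~$S$, for each bounded subset of $\A$ there is $\rho>0$ so
that
$$
(z,q):Z_a\cap\{|z|<\rho\}\to\{|z|<\rho\}\times S
$$
is a diffeomorphism for all $a$ in this subset, {\em including those
in~$\Delta$}. Writing $z=e^{-t-i\alpha}$, we thus identify the ends of all the
$V_a$ with the end of one cylinder $\R\times S^1\times S$. All local
trivializations of the family $\{V_a\}$ will be taken to be the identity on the
end. In particular, a loop in $\A\minus\Delta$ based at $a$ has a monodromy
diffeomorphism of $V_a$ with compact support, defined up to compactly supported
isotopy.

The cylinder has the Calabi--Yau structure
$$
\om_\infty=dt\we d\alpha+\om_I,\qquad
\Om_\infty=(d\alpha-i\,dt)\we(\om_J+i\om_K).
$$
A meromorphic 3-form on $Y$ with divisor $-S$ pulls back to a nowhere vanishing
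holomorphic form $\Om_a$ on~$V_a$, for $a\notin\Delta$. Its residue along $S$
does not depend on~$a$. A smooth form on $\{|z|<\rho\}\times S$ whose pull-back
to $\{z=0\}$ vanishes is $O(e^{-t})$, with all derivatives, in the cylindrical
metric. Therefore, after one rescaling, $\Om_a-\Om_\infty=O(e^{-t})$ with all
derivatives, smoothly in~$a$.

We use the following result \cite[Thm.~4.1]{HHN}. Let $\om$ be an asymptotically
cylindrical K\"ahler form in complex dimension~$n$, and let $F$ be a function
decaying exponentially with all derivatives, with $\int(e^F-1)\om^n=0$. Then
there is a unique exponentially decaying $u$ such that $\om+i\p\bar\p u$ is
K\"ahler with volume form $e^F\om^n$. The dependence on parameters is handled by
the implicit function theorem, as in \cite[\S5]{kov-def} and \cite{CMR}.

\begin{prop}\label{family}
Let $Q\subset\A\minus\Delta$ be compact. There are $\delta>0$ and, for each
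$a\in Q$, a K\"ahler form $\om_a\in[\kappa]$ on $V_a$ such that
$4\om_a^3=3i\,\Om_a\we\overline\Om_a$ and $\om_a-\om_\infty=O(e^{-\delta t})$
with all derivatives. These forms depend continuously on $a$ in each $C^k$ norm
with weight $e^{\delta t}$.
\end{prop}

\begin{proof}
All choices below are uniform for $a$ in a neighbourhood of~$Q$. Choose
$h\in C^\infty(Y)$ such that $\kappa+i\p\bar\p h$ restricts to $\om_I$ on~$S$.
Decrease $\rho$ so that this form is positive on the fibres of $z$ over
$\{|z|<\rho\}$. Let $\chi(z)$ be a cut-off function supported in this disc and
equal to~1 near~$0$. Then $\eta_a=\kappa+i\p\bar\p(\chi h)$ is positive on these
fibres and equals $\kappa$ elsewhere. If $\varpi$ is the pull-back of the
Fubini--Study form of area~1, then $\eta_a+\lambda_0\varpi$ is K\"ahler on $Z_a$
for a large constant~$\lambda_0$.

Let $\beta\ge0$ be a smooth function on $\R$, equal to 0 on $(-\infty,0]$ and to
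1 on $[1,\infty)$. For $\lambda\geq0$ and large $R$, the form
$$
\om_a^0=\eta_a+(\lambda_0+\lambda)\varpi+\beta(t-R)\,dt\we d\alpha
$$
is K\"ahler on $V_a$ and differs from $\om_\infty$ by $O(e^{-t})$. The last two
terms are pulled back from the base, so
$$
\int_{V_a}\bigl(4(\om_a^0)^3-3i\,\Om_a\we\overline\Om_a\bigr)
=12\,(\lambda-2\pi R)\int_S\om_I^2+I(a),
$$
where $I$ is a smooth function independent of $\lambda$ and~$R$. Fix a large
$R$. There is then a smooth positive function $\lambda(a)$ for which the
integral vanishes, and the result quoted above gives a solution
$\om_a=\om_a^0+i\p\bar\p u_a$.

Trivialize the family near a point $a_0\in Q$. For small $\delta>0$, the
expression
$$
(a,u)\mapsto4(\om_a^0+i\p\bar\p u)^3-3i\,\Om_a\we\overline\Om_a,
$$
with $\p\bar\p$ taken in the complex structure of~$V_a$, is a smooth map for $u$
in the weighted H\"older space $e^{-\delta t}C^{k+2,1/2}$. It takes values in
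the 6-forms in $e^{-\delta t}C^{k,1/2}$ with integral zero. At $(a_0,u_{a_0})$
its derivative in $u$ is a non-zero multiple of the Laplacian times the volume
form, which is an isomorphism between these spaces. The implicit function
theorem gives a smooth family of solutions near~$a_0$. It coincides with $u_a$
by uniqueness. Finally, cover $Q$ by finitely many such neighbourhoods and take
the least of the~$\delta$'s.
\end{proof}

By \cite[Thm.~E]{HHN}, the form $\om_a$ does not depend on the choices made in
the proof.

Now take two sets of data as above, labelled by~$\pm$, and suppose that there is
a diffeomorphism $r:S_+\to S_-$ with
$$
r^*\om_I^-=\om_J^+,\qquad r^*\om_J^-=\om_I^+,\qquad r^*\om_K^-=-\om_K^+.
$$
Many such pairs are constructed in \cite{kov,CHNP}. This matching condition does
not involve the sections~$a_\pm$. Each $S^1\times V_{a_\pm}$ has the
torsion-free $G_2$-structure $d\theta\we\om_{a_\pm}+\operatorname{Re}\Om_{a_\pm}$.
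Truncate both manifolds at $t=T+1$ and identify the regions $T<t<T+1$, using~$r$,
reversing $t$ and exchanging the circles $\theta$ and~$\alpha$. The result is
the {\em twisted connected sum} $M_T(a_+,a_-)$. It is simply-connected, and the
identification matches the two limiting $G_2$-structures \cite{kov,CHNP}.

We need the gluing theorem of \cite{kov} with parameters. The dependence on the
gluing data is also treated in \cite{nordstrom}.

\begin{prop}\label{glue}
Let $Q_\pm\subset\A_\pm\minus\Delta_\pm$ be compact. For all large $T$ the glued
torsion-free $G_2$-structure on $M_T(a_+,a_-)$ exists for all
$(a_+,a_-)\in Q_+\times Q_-$ and depends continuously on $(a_+,a_-)$.
\end{prop}

\begin{proof}
On each end, the 3-form and its Hodge dual differ from their limits by closed,
exponentially decaying forms. Integration in $t$ gives exponentially decaying
primitives of these differences. Cutting off the primitives on $T-1\le t\le T$
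produces a closed $G_2$-structure $\ph'$ and a closed 4-form $\Theta$ on
$M_T(a_+,a_-)$, both continuous in~$a_\pm$. The form $*\ph'-\Theta$ is supported
in a region of bounded volume and is $O(e^{-\delta T})$ with all derivatives.
The curvature of $\ph'$ is bounded and its injectivity radius is bounded below.
By Proposition~\ref{family}, these bounds are uniform in $T$ and~$a_\pm$.

Joyce's theorem \cite[Thm.~11.6.1]{joyce} gives a torsion-free structure
$\ph'+d\xi$, $C^0$-close to~$\ph'$, whenever $*\ph'-\Theta$ is small in $C^0$
and $L^2$ and its differential is small in~$L^{14}$. The smallness required
depends only on the bounds for curvature and injectivity radius, so the theorem
applies for all $a_\pm\in Q_\pm$ once $T$ is large.

The form $\xi$ is constructed in \cite[\S11.8]{joyce} by an iteration. Each step
solves a linear equation for the Hodge Laplacian and so is continuous in the
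parameters. The iteration converges at a geometric rate depending only on the
same bounds. Hence the limit is continuous in the parameters, and it is so in
the $C^\infty$ topology by regularity for the elliptic equation that it solves.
\end{proof}

Fix base points $a_\pm$ and write $V_\pm=V_{a_\pm}$ and $M=M_T(a_+,a_-)$. If $f$
is the monodromy of a loop in $\A_\pm\minus\Delta_\pm$, then for large $T$ the
map $\mathrm{id}_{S^1}\times f$ extends by the identity to a diffeomorphism
$\hat f$ of~$M$.

\begin{cor}\label{loops}
Given finitely many such loops, the corresponding diffeomorphisms $\hat f$
preserve $\T_0$ for all large~$T$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{glue} with $Q_\pm$ containing the loops. Trivializing the
family along one of the loops, we obtain a continuous path of torsion-free
structures on $M$ from the glued structure $\ph$ to~$\hat f^*\ph$. So $\hat f$
maps the component of $\ph$ to itself.
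\end{proof}

\section{The vanishing cycles}
\label{four}

We return to one Fano threefold $Y$ and write $V$ for the member of the family
over the base point. As $H^1(Y,\mathcal O_Y)=0$, the curves $C_a$ fill out the
complete linear system of the very ample line bundle $H=-K_Y|_S$. Thus $\Delta$
is a cone over the dual variety of~$S$, which is an irreducible hypersurface.
The sections $a$ for which $C_a$ has one node and no other singularities form a
connected open subset $\Delta'$ of the smooth locus of~$\Delta$. We refer to
\cite{lamotke} for the Lefschetz theory used below.

The singular points of $V_a$ correspond to those of~$C_a$. Indeed, choose local
coordinates $(x,u,v)$ on $Y$ and a local trivialization of $-K_Y$ in which
$\sigma=x$, and write $a=g(u,v)+x\,h(x,u,v)$. With $x'=w-h$ as a new coordinate,
the equation of $V_a$ becomes
\begin{equation}\label{susp}
g(u,v)=xx',
\end{equation}
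and $g=0$ is the equation of~$C_a$. So for $a\in\Delta'$ the threefold $V_a$ has
one node.

Consider a loop which runs from the base point towards a point of~$\Delta'$,
circles $\Delta'$ once and returns along the same path. The ends of the $V_a$
are trivialized across~$\Delta$, so the monodromy of this loop is the Dehn twist
in an embedded 3-sphere $L\subset V$. We call these the {\em vanishing spheres}.

\begin{prop}\label{span}
The vanishing spheres span a subspace of $H_3(V)$ of codimension at
most~$b^3(Y)$.
\end{prop}

\begin{proof}
Take a general line $a+sb$, $s\in\C$, in~$\A$. It meets $\Delta$ transversely at
points of~$\Delta'$, the curve $C_b$ is smooth, and the divisors of $a,b,\sigma$
meet transversely in a finite set. Hence
$$
\V=\{(y,w,s)\in Y\times\C^2:a(y)+s\,b(y)=w\,\sigma(y)\}
$$
is smooth. The function $s$ on $\V$ has only non-degenerate critical points and
is a locally trivial fibration away from its critical values. Up to homotopy,
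$\V$ is therefore obtained from $V$ by attaching 4-cells along vanishing
spheres. It remains to show that $\dim H_3(\V)\le b^3(Y)$.

The part of $\V$ lying over $Y\minus C_b$ is a bundle of affine lines. Its
complement is a finite union of copies of~$\C^2$, of real codimension~4. So
$H_3(Y\minus C_b)$ maps onto $H_3(\V)$. The curve $C_b$ is connected and has
non-zero intersection with an ample divisor, so the map
$H_4(Y)\to H_4(Y,Y\minus C_b)\cong\R$ is onto. By the exact sequence of the
pair, $H_3(Y\minus C_b)$ injects into $H_3(Y)$.
\end{proof}

\begin{prop}\label{partner}
For each vanishing sphere $L$ there is a vanishing sphere $L'$ with
$L\cdot L'=\pm1$.
\end{prop}

\begin{proof}
Since $\Delta'$ is connected, the monodromy group permutes the classes $\pm[L]$
transitively. It preserves the intersection form, so it suffices to find one
such pair.

We first show that $|H|\cong\CP^N$ contains a reduced curve with a singular point
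which is not a node. The set
$$
P=\{(y,C)\in S\times|H|: C\text{ is singular at }y\}
$$
is a projective bundle over $S$, irreducible of dimension $N-1$. It maps onto
the dual variety, which has the same dimension. The fibre over a non-reduced
curve has positive dimension, so the non-reduced curves form a set of dimension
at most $N-3$. A general plane in $|H|$ misses this set, and the preimage of
the plane in $P$ contains a complete curve.

The determinant of the Hessian at $y$ of the equation of $C$ is a section over
$P$ of $(K_S\otimes H)^2\boxtimes\mathcal O(2)$. This line bundle is ample, as
$K_S$ is trivial, so the section vanishes somewhere on the complete curve. We
obtain a reduced $C_{a_0}$ with a singular point $y$ which is not a node.

By~\eqref{susp}, $V_{a_0}$ has a corresponding isolated singularity which is not
a node. It is a critical point of the function $(w\sigma-a_0)/b$, where $b$ is a
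general section. For a general $a_1$ near~$a_0$, the function $(w\sigma-a_1)/b$
is a Morsification. Its level sets are open pieces of the threefolds
$V_{a_1+sb}$, so its vanishing cycles, transported to the base point, are
vanishing spheres in our sense.

An isolated hypersurface singularity other than a node is adjacent to the
singularity~$A_2$. Consequently it has two vanishing cycles with intersection
number~$\pm1$, and its set of vanishing cycles does not depend on the
Morsification \cite[\S\S2--3]{AGV}. This gives the required pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L$ be a vanishing sphere in $V_+$ or~$V_-$. It defines a 3-cycle
$\{\mathrm{pt}\}\times L$ and a 4-cycle $S^1\times L$ in~$M$. Let $\ell_L$ be
the linear form on $H^3(M)$ given by integration over the former, and let
$e_L\in H^3(M)$ be the Poincar\'e dual of the latter.

The diffeomorphism $\tau_L$ of $M$ induced by the Dehn twist is supported in a
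tubular neighbourhood of $S^1\times L$. A general 3-cycle meets this
neighbourhood in normal discs, and by the Picard--Lefschetz formula $\tau_L$
changes each of these by $\pm[L]$. Dually,
\begin{equation}\label{PL}
\tau_L^*\,c=c\pm\ell_L(c)\,e_L,\qquad c\in H^3(M).
\end{equation}
If $L$ and $L'$ lie in the same threefold, then
$\ell_{L'}(e_L)=\pm L\cdot L'$. In particular $\ell_L(e_L)=0$, since the
intersection form in degree 3 is skew-symmetric.

Choose finitely many vanishing spheres $L_1,\dots,L_m$ whose classes span the
same subspaces of $H_3(V_+)$ and $H_3(V_-)$ as all the vanishing spheres. For
each $L_j$ choose $L_j'$ as in Proposition~\ref{partner}. Let $\Gamma$ be the
group generated by the $\tau_{L_j}$ and~$\tau_{L_j'}$. By
Corollary~\ref{loops}, $\Gamma$ preserves $\T_0$ when $T$ is large. Put
$$
P_j=\R e_{L_j}+\R e_{L_j'},\qquad E=P_1+\dots+P_m .
$$
By~\eqref{PL} and Lemma~\ref{sl2}, the orbit of $c$ under the subgroup generated
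by $\tau_{L_j}$ and $\tau_{L_j'}$ is a dense subset of $c+P_j$ whenever
$\ell_{L_j}(c)$ and $\ell_{L_j'}(c)$ are linearly independent over~$\Q$. The
classes of $L_j$ and $L_j'$ are linearly independent in $H_3(M)$ because they
pair non-degenerately with~$P_j$. Part (i) follows from
Proposition~\ref{transfer}, with $U=\T_0$, $L=L_1$ and $L'=L_1'$.

For (ii), let $O\subset H^3(M)$ be open. The classes satisfying the above
independence condition for a given $j$ are dense in the open set $\Gamma O$. So
the closure of $\Gamma O$ is invariant under the translations by each~$P_j$,
hence under the translations by~$E$. It follows that $(O+E)\minus\Gamma O$ lies
in the boundary of the open set $\Gamma O$ and is nowhere dense.

Remove these sets from $H^3(M)$, for all $O$ in a countable basis of the
topology. If $c$ is in the remaining residual set and $c+E$ meets a basic open
set~$O$, then $c\in\Gamma O$. Thus $\Gamma c$, which lies in $c+E$
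by~\eqref{PL}, is dense in $c+E$, and Proposition~\ref{transfer} applies.

It remains to estimate the codimension of~$E$, which we regard as a subspace of
$H_4(M)$. For either block, with compactification $Z$, there is the Gysin
sequence
$$
0\to H_4(V)\to H_4(Z)\to H_2(S)\to H_3(V),
$$
where the last map takes a cycle to its product with the $\alpha$-circle. We
have $H_4(Z)\cong H^2(Y)\oplus\R[S]$. The class $[S]$ maps to zero in $H_2(S)$,
and $H^2(Y)$ injects by the Lefschetz theorem. So $H_4(V)$ is spanned by the
class of a K3 fibre, and the kernel of $H_2(S)\to H_3(V)$ has
dimension~$b^2(Y)$.

Consider the Mayer--Vietoris sequence for the decomposition of $M$ along
$T^2\times S$. We have
$$
H_4(S^1\times V_\pm)=\bigl([S^1]\times H_3(V_\pm)\bigr)\oplus\R[S],
$$
and the class $[S]$ is common to both sides. By Proposition~\ref{span}, $E$ has
codimension at most $1+b^3(Y_+)+b^3(Y_-)$ in the sum of the images of these two
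spaces in $H_4(M)$.

The quotient of $H_4(M)$ by that sum is the kernel of
$$
H_3(T^2\times S)\to H_3(S^1\times V_+)\oplus H_3(S^1\times V_-).
$$
The two factors of $T^2$ are the $\alpha$-circles of $V_+$ and~$V_-$. A class in
the kernel is therefore a sum of their products with classes
$x_\pm\in H_2(S)$, where $x_\pm$ lies in the kernel of
$H_2(S)\to H_3(V_\pm)$. So the quotient has dimension at most
$b^2(Y_+)+b^2(Y_-)$, which completes the proof.
\end{proof}

\begin{rem}
The proof of (i) varies only~$V_+$. It applies equally when $V_-$ is any
simply-connected asymptotically cylindrical Calabi--Yau threefold
matching~$V_+$.
\end{rem}

\section{The image of the period map}
\label{five}

Now let $M$ be any compact oriented simply-connected 7-manifold. The subspace
$K\subset H^3(M)$ is defined over~$\Q$. We use the following two results.

First, for a closed simply-connected manifold of dimension at least~6, consider
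the algebraic group of those automorphisms of the rational cohomology ring which
are induced by rational self-equivalences and fix the Pontryagin classes.
Sullivan proved that the automorphisms induced by diffeomorphisms form an
arithmetic subgroup of this group \cite[Thms.~10.3 and~13.3]{sullivan}.

Second, in dimension~7 an automorphism of the rational cohomology ring is
induced by a rational self-equivalence if and only if it preserves the
Bianchi--Massey tensor \cite[Thm.~1.2]{CN}. This tensor is a linear map from a
subspace of $\Sym^2\Sym^2H^2(M,\Q)$ to $H^7(M,\Q)$.

\begin{prop}\label{transvections}
There is an integer $N>0$ such that, for every integral class $v\in K$ and every
integral linear form $\ell$ on $H^3(M)$ with $\ell(v)=0$, the map
$c\mapsto c+N\ell(c)v$ is induced by an orientation-preserving diffeomorphism
of~$M$.
\end{prop}

\begin{proof}
Let $G$ be the group of automorphisms of $H^3(M,\Q)$ which preserve $K$ and
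induce the identity on the quotient by~$K$. Let $g\in G$ act on $H^4$ by the
inverse transpose with respect to Poincar\'e duality, and trivially on
$H^0,H^2,H^5,H^7$. The remaining groups $H^1$ and $H^6$ vanish.

Then $g$ fixes the annihilator of $K$ in $H^4$ pointwise. This annihilator is
spanned by $p_1(M)$ and $H^2\cup H^2$. So $g$ fixes $p_1(M)$ and respects the
product $H^2\times H^2\to H^4$. It respects $H^2\times H^3\to H^5$ as well,
because $x\cup y\cup gc=x\cup y\cup c$ for all $x,y\in H^2$. It respects the
products into $H^7$ by construction. Thus $g$ is a ring automorphism. It
preserves the Bianchi--Massey tensor, since it is the identity on $H^2$
and~$H^7$.

By the two results quoted above, a subgroup of finite index in the integral
points of $G$ is induced by diffeomorphisms. These preserve the orientation.
Such a subgroup contains the $N$-th powers of all the integral points, for
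some~$N$. The $N$-th power of $c\mapsto c+\ell(c)v$ is
$c\mapsto c+N\ell(c)v$.
\end{proof}

Let $\Gamma$ be the group generated by these diffeomorphisms. It preserves each
translate of~$K$.

\begin{lem}\label{closed}
Suppose that $\dim K\ge2$ and let $A\ne K$ be a translate of~$K$. A closed
$\Gamma$-invariant subset $B\subset A$ is either all of $A$, or is discrete and
contains no irrational classes.
\end{lem}

\begin{proof}
Choose a basis $e_1,\dots,e_n$ of the integral lattice in $H^3(M)$ such that
$e_1,\dots,e_k$ span~$K$, and let $x_1,\dots,x_n$ be the dual coordinates. We
may assume that $x_n$ is a non-zero constant on~$A$.

Suppose that $c\in B$ is irrational, so that $x_j(c)/x_n(c)\notin\Q$ for
some~$j$. Let $i\le k$, $i\ne j$. The maps of Proposition~\ref{transvections}
with $v=e_i$ and $\ell\in\Z x_j+\Z x_n$ move $c$ by a dense set of multiples
of~$e_i$, without changing $x_j$ or~$x_n$. It follows that $B$ contains
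$$
A'=c+\operatorname{span}\{e_i:i\le k,\ i\ne j\}.
$$
If $j>k$, then $A'=A$. If $j\le k$, choose $i\le k$ with $i\ne j$. The ratio
$x_i/x_n$ is irrational on a dense subset of~$A'$. By the same argument, $B$
contains the line in the direction $e_j$ through each point of this subset. So
again $B=A$.

Now suppose that $B\neq A$ and that a sequence $c_s\in B\minus\{c\}$ converges to
$c\in B$. By the above, $c$ is a multiple of a rational class. Passing to a
subsequence, we have $x_j(c_s)\ne x_j(c)$ for some $j\le k$ and all~$s$. Choose
a non-zero form $\ell\in\Z x_j+\Z x_n$ with $\ell(c)=0$. Its $x_j$-coefficient is
non-zero, so $\ell(c_s)\ne0$, and $\ell(c_s)\to0$.

For $i\le k$, $i\ne j$, the set $B$ contains $c_s+\Z N\ell(c_s)e_i$. In the limit
it contains the line $c+\R e_i$. This line contains irrational classes, which
contradicts $B\ne A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{image}]
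We have $A\ne K$ by~\eqref{necessary}. The set $A\minus\pi(\T)$ is closed,
$\Gamma$-invariant and not all of~$A$, so Lemma~\ref{closed} gives the first
assertion. The lemma also shows that the $\Gamma$-orbit of an irrational
$c\in A$ is dense in~$A$. The second assertion follows from
Proposition~\ref{transfer} with $U=\T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{half}]
In this case $K$ is the hyperplane annihilated by $p_1(M)$. The image of $\pi$
lies in the half-space by~\eqref{necessary} and is invariant under positive
rescalings. So it meets $A=\{c:p_1(M)\cup c=-1\}$, and Theorem~\ref{image}
applies to~$A$. The maps of Proposition~\ref{transvections} with
$\ell(c)=p_1(M)\cup c$ act on $A$ as a cocompact lattice of translations. The
closed discrete set $A\minus\pi(\T)$ is finite modulo this lattice.
\end{proof}

\section{Examples}
\label{examples}

\subsection{Two projective spaces}
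\label{proj}

Take $Y_+=Y_-=\CP^3$. Then $S_\pm$ are quartic surfaces and the $C_a$ are curves
of genus~33. The quartics can be chosen to satisfy the matching condition, and
the resulting twisted connected sum has $b^2(M)=0$ and $b^3(M)=155$
\cite{kov,CHNP}.

The subspace $E$ in Theorem~\ref{main} has codimension at most~3. So for a
generic $\ph\in\T_0$, the deformations of $\ph$ which have exactly the periods
of $\ph$ are dense, up to diffeomorphism, in a submanifold of dimension at least
152 of the 155-dimensional space~$\T_0$.

Corollary~\ref{half} applies to $M$ as well. Every irrational class $c$ with
$p_1(M)\cup c<0$ is the class of a holonomy $G_2$ structure, and by
Theorem~\ref{image} there are infinitely many non-isometric such structures.

\subsection{The generalized Kummer construction}

Joyce's first example \cite[\S12.2]{joyce} is the resolution $M$ of the quotient
of $T^7=\R^7/\Z^7$ by the group of order 8 generated by
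\begin{align*}
x&\mapsto(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
x&\mapsto(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
x&\mapsto(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
\end{align*}
The singular set consists of twelve 3-tori. A neighbourhood of each is replaced
by the product of $T^3$ with a piece of the Eguchi--Hanson space. The manifold
$M$ is simply-connected, with $b^2=12$ and $b^3=43$.

\begin{prop}
An irrational class $c\in H^3(M)$ contains a torsion-free $G_2$-structure if and
only if $x\cup x\cup c<0$ for all non-zero $x\in H^2(M)$. In that case the
volumes of the torsion-free $G_2$-structures in $c$ are dense in $(0,\infty)$.
\end{prop}

\begin{proof}
Each singular torus is parallel to one of the coordinate tori $x_1x_2x_3$,
$x_1x_4x_5$, $x_2x_4x_6$. Let $T_1,T_2,T_3\in H_3(M)$ be the classes of general
translates of these three.

The twelve exceptional sets $T^3\times S^2$ are disjoint and their Poincar\'e
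duals form a basis of $H^2(M)$. The square of each is dual to $-2T_j$ for the
corresponding~$j$. The manifold $M$ has a metric which is flat away from the
exceptional sets and is a product with a flat $T^3$ near them. By Chern--Weil
theory, $p_1(M)$ is then dual to a combination of the~$T_j$. So $K$ is the
annihilator of $T_1,T_2,T_3$ and has dimension at least~40. The condition in the
statement says that the three periods $c(T_j)$ are positive. It is necessary
by~\eqref{necessary}.

For $r_1,\dots,r_7>0$, replace $dx_i$ by $r_i\,dx_i$ in the standard 3-form on
$T^7$. This gives an invariant flat $G_2$-structure. Its periods over the $T_j$
are $r_1r_2r_3$, $r_1r_4r_5$ and $r_2r_4r_6$, and the quotient has volume
$r_1\cdots r_7/8$.

Joyce's construction gives closed $G_2$-structures on $M$ which agree with the
flat one outside small neighbourhoods of the exceptional sets, and torsion-free
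structures in the same classes. These have the same three periods, and their
volumes tend to $r_1\cdots r_7/8$ as the exceptional spheres shrink.

If the $c(T_j)$ are positive, choose $r_1,\dots,r_6$ to give these periods and
let $r_7$ be arbitrary. We see that $c+K$ meets the image of $\pi$ and that the
volumes of the structures in $\pi^{-1}(c+K)$ are dense in $(0,\infty)$. Now
apply Theorem~\ref{image}.
\end{proof}

In particular, Hitchin's functional is unbounded above on each of these classes,
and its critical values are dense in the positive half-line.

\end{document}
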